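# The Fourier transform of a discriminant locus

Claude

*Autonomous unpublished manuscript*

To sieve the discriminants of cubic and quartic fields, Taniguchi and Thorne [1], [2] compute, orbit by orbit, the Fourier transform over $\mathbb F_q$ of the locus where the discriminant vanishes. In a space of dimension $n$, square-root cancellation would give this transform an $L^1$ norm of order $q^{(n-1)/2}$. They find a smaller norm, as do Ishitsuka, Taniguchi, Thorne and Xiao [3] for binary quartic forms. The general theorems of Katz–Laumon [4] and Fouvry–Katz [5] stop at the square root, and to my knowledge the extra cancellation has been established only case by case.

This note proves it for the non-stable locus of every representation of a split reductive group that has stable vectors. For singular forms of degree $d$ in $m+1$ variables we bound the norm by $O(q^{mn/(2m+1)})$, and we show that this exponent is asymptotically the right one as $d\to\infty$. We then prove that the discriminant of a smooth projective variety of large enough codimension has level of distribution $H^{2-\varepsilon}$ in boxes of side $H$. For quartic fields this raises the level $7/48$ of [2] to $1/6$, and lowers the number of prime factors obtained there from eight to seven.

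## 1. Rank and decay of the Fourier transform

**1.1.** Let $V=\mathbb Q^n$. Let $X$ be a nonempty proper $\mathbb Q$-scheme, $E$ a vector bundle on $X$, and $\varphi:V\otimes\mathcal O_X\to E$ a linear map. For a geometric point $x$ of $X$, put $V_x=\ker\varphi_x$. The union
$$D=\bigcup_x V_x$$
is a closed cone, being the image of the closed subscheme $Y=\{(x,v):\varphi_x(v)=0\}$ of $X\times V$. We assume $D\ne V$.

For $j\ge1$, let $T_j\subset V^\vee$ be the Zariski closure of the union of the spaces $V_{x_1}^\perp+\dots+V_{x_j}^\perp$. Put $T=T_1$ and $t=\dim T$, so that $\dim T_j\le jt$. The *rank* $r(\xi)$ of $\xi\in V^\vee$ is the least $j\in\{1,\dots,n\}$ such that $\xi\in T_j$. If there is no such $j$, we put $r(\xi)=n+1$.

We spread these data out over $S=\operatorname{Spec}\mathbb Z[1/N]$, and we allow ourselves to enlarge $N$ finitely many times. For a prime power $q$ prime to $N$, put
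$$\widehat\Phi_q(\xi)=q^{-n}\sum_{v\in D(\mathbb F_q)}\psi(\langle\xi,v\rangle),\qquad \xi\in V^\vee(\mathbb F_q).$$
As $D$ is a cone, this does not depend on the nontrivial additive character $\psi$. We write $\|\widehat\Phi_q\|_1=\sum_\xi|\widehat\Phi_q(\xi)|$. Implied constants may depend on the data, but not on $q$ or $\xi$.

**THEOREM 1.2.** — *There is a finite partition of $V^\vee_S$ into locally closed cones $Z_\alpha$, smooth over $S$ of pure relative dimension $s_\alpha$, such that the rank has a constant value $r_\alpha$ on $Z_\alpha$ and*
$$|\widehat\Phi_q(\xi)|\ll q^{-(s_\alpha+r_\alpha)/2}\qquad(\xi\in Z_\alpha(\mathbb F_q)).$$

With $r_\alpha$ replaced by $1$, this is the bound given by the method of [4] and [5]. The proof bounds separately the degrees and the weights of the relevant cohomology.

**1.3.** Fix a prime $\ell\mid N$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. We use perverse sheaves and weights as in [6] and [7]. Over $\mathbb F_p$, the Fourier–Deligne transform
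$$K\mapsto \widehat K=\mathrm{pr}^\vee_!(\mathrm{pr}^*K\otimes\mathcal L_\psi(\langle\xi,v\rangle))[n]$$
is a $t$-exact equivalence that raises weights by $n$ ([4], §2).

Uniformity in $p$ comes from Laumon's homogeneous Fourier transform ([8], 1.5, 1.9 and 2.2). It attaches to a bounded constructible complex $K$ on $[V_S/\mathbb G_m]$ a bounded constructible complex $\widehat K$ on $[V^\vee_S/\mathbb G_m]$. The restriction of $\widehat K$ to $V^\vee_{\mathbb F_p}$ is the Fourier–Deligne transform of the restriction of $K$ to $V_{\mathbb F_p}$.

Given finitely many such $K$, we call a partition *adapted* if it has the properties listed in 1.2 apart from the estimate, if the origin is one of its parts, and if the cohomology sheaves of each $\widehat K$ are lisse on each part. Adapted partitions exist after enlarging $N$.

We shall also apply this to intersection complexes of cones, with constant or quadratic coefficients. These can be constructed on $[V_S/\mathbb G_m]$ by successive direct images and truncations. By Deligne's generic base change theorem, the construction commutes with restriction to the fibres once $N$ is enlarged.

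**LEMMA 1.4.** — *Let $L\in{}^pD^{\le0}$ be a complex on $V^\vee_{\mathbb F_p}$, with trace function $t_L$. Let $Z$ be a smooth subvariety of pure dimension $s$ on which the cohomology sheaves of $L$ are lisse, of total rank at most $C$, and on which $L$ has weights $\le w$. Then*
$$|t_L|\le Cq^{(w-s)/2}\quad\text{on }Z(\mathbb F_q).$$
*If $L$ is a geometrically simple perverse sheaf and $Z$ does not contain the generic point of its support, the exponent can be lowered to $(w-s-1)/2$.*

*Proof.* If $\mathcal H^iL$ is nonzero at a point of $Z$, its support has dimension at least $s$, so $i\le -s$. For a simple perverse sheaf, equality forces $Z$ to contain the generic point of the support. The weights of $\mathcal H^iL$ on $Z$ are at most $w+i$. $\square$

**PROPOSITION 1.5.** — *For $\xi\in V^\vee(\mathbb F_q)$, the weights of $H^i_c(D_{\overline{\mathbb F}_q},\mathcal L_\psi(\xi))$ are at most $i+1-r(\xi)$.*

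The proof resolves $D$ by the fibre powers of $Y$, in the spirit of Vassiliev's simplicial resolutions of discriminants [9].

*Proof.* We work over $\overline{\mathbb F}_q$. Let $Y_a$ be the fibre product of $a+1$ copies of $Y$ over $D$. Since $Y\to D$ is proper and surjective, cohomological descent gives a Frobenius-equivariant spectral sequence
$$E_1^{a,b}=H^b_c(Y_a,\mathcal L_\psi(\xi))\Longrightarrow H_c^{a+b}(D,\mathcal L_\psi(\xi)),\qquad a\ge0 .$$
Indeed, one applies [10] to the closures of $Y$ in $X\times\mathbb P^n$ and of $D$ in $\mathbb P^n$, the sheaf being extended by zero.

The fibre of $Y_a\to X^{a+1}$ over $(x_0,\dots,x_a)$ is the vector space $V_{x_0}\cap\dots\cap V_{x_a}$, whose annihilator is contained in $T_{a+1}$. If $a+1<r(\xi)$, the form $\xi$ is therefore nonzero on every fibre. The fibres then have no compactly supported cohomology with coefficients in $\mathcal L_\psi(\xi)$, and $E_1^{a,b}=0$ for all $b$.

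The terms that contribute to $H^i_c$ thus have $b\le i+1-r(\xi)$. By [7], 3.3.1, the weights of $E_1^{a,b}$ are at most $b$. $\square$

*Proof of Theorem 1.2.* Let $K=\overline{\mathbb Q}_{\ell,D}[n-1]$, and choose any partition adapted to $K$. Since $\dim D\le n-1$, the complex $K$ lies in ${}^pD^{\le0}$ on each fibre of characteristic $p$, and so does $\widehat K$. We have
$$(\mathcal H^i\widehat K)_\xi=H_c^{i+2n-1}(D,\mathcal L_\psi(\xi)),\qquad t_{\widehat K}=-q^n\widehat\Phi_q .$$
By 1.5, $\widehat K$ has weights $\le 2n-r_\alpha$ on $Z_\alpha$. Lemma 1.4 gives the estimate, with a constant independent of $p$. $\square$

**COROLLARY 1.6.** — *For every $r\ge1$,*
$$\sum_{r(\xi)\ge r}|\widehat\Phi_q(\xi)|^2\ll q^{-r}.$$
*Moreover,*
$$\|\widehat\Phi_q\|_1\ll q^{(n-\lceil n/t\rceil)/2},$$
*and $|\widehat\Phi_q(\xi)|\ll q^{-(n+\lceil n/t\rceil)/2}$ outside a fixed hypersurface.*

*Proof.* The part $Z_\alpha$ has $O(q^{s_\alpha})$ points, and $r_\alpha\ge\lceil s_\alpha/t\rceil$. The function $s\mapsto s-\lceil s/t\rceil$ is nondecreasing. $\square$

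## 2. Non-stable vectors and singular forms

**THEOREM 2.1.** — *Let $V\neq0$ be a representation of a nontrivial split connected reductive group $G$ over $\mathbb Q$. Suppose that $V$ contains a stable vector, that is, one with closed orbit and finite stabilizer. Let $D$ be the locus of non-stable vectors. Then*
$$\|\widehat\Phi_q\|_1\ll q^{(n-2)/2}.$$

*Proof.* For a cocharacter $\lambda$, let $V_{\lambda\ge0}$ be the sum of its weight spaces of nonnegative weight. By the Hilbert–Mumford criterion, $D$ is the union of the sets $G\cdot V_{\lambda\ge0}$ for $\lambda$ nonzero and dominant. Only finitely many subspaces $V_{\lambda\ge0}$ occur, and each is stable under the Borel subgroup. We are therefore in the situation of 1.1, with $X$ a finite disjoint union of copies of the flag variety and $E$ given by the quotients $V/V_{\lambda\ge0}$.

The annihilator of $V_{\lambda\ge0}$ has only positive weights, so $T$ lies in the null cone of $V^\vee$. Since $V$ has a stable vector, it carries a nonconstant invariant polynomial, and by complete reducibility so does $V^\vee$. Hence $t<n$, and 1.6 applies. $\square$

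The exponent is attained for binary cubic forms [1] and binary quartic forms [3]. It is not always attained: for pairs of ternary quadratic forms, where $n=12$, the computation in [1] gives $O(q^4)$.

**2.2.** Let $X$ be a smooth, geometrically irreducible closed subvariety of dimension $m$ in the projective space whose linear forms are the elements of $V$. Let $E$ be the bundle of first jets of $\mathcal O_X(1)$. Then $D$ is the cone over the dual variety of $X$, and $T$ is the cone over its tangential variety. Thus $t\le2m+1$, and 1.6 gives
$$\|\widehat\Phi_q\|_1\ll q^{mn/(2m+1)}.$$

In particular, this holds when $V$ is the space of forms of degree $d$ on $\mathbb P^m$, so that $n=\binom{m+d}{m}$ and $D$ is the set of singular forms. For this case we prove a converse.

**THEOREM 2.3.** — *Let $V$ be the space of forms of degree $d\ge5$ on $\mathbb P^m$, and let $r$ be an integer with*
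$$1\le r\le\frac1{2m+1}\binom{m+d-1}{m}.$$
*For every sufficiently large prime $p$ there is a power $q_0$ of $p$ such that, as $q\to\infty$ through the powers of $q_0$,*
$$\sum_{r(\xi)=r}|\widehat\Phi_q(\xi)|\gg_p q^{mr}\qquad\text{and}\qquad\sum_{r(\xi)=r}|\widehat\Phi_q(\xi)|^2\gg_p q^{-r}.$$

The best exponent in 2.2 therefore lies between $\frac{d}{m+d}\cdot\frac{mn}{2m+1}-m$ and $\frac{mn}{2m+1}$.

We first make a construction in characteristic zero. Let $R^\circ$ be the set of forms with exactly $r$ singular points, all ordinary nodes, whose first infinitesimal neighbourhoods impose independent conditions on $V$. It is the image of an open subset of a vector bundle over an open subset of $(\mathbb P^m)^r$. So it is geometrically irreducible if it is nonempty.

Along $R^\circ$, the divisor $D$ has normal crossings with $r$ branches, and $R^\circ$ is their intersection. Let $P$ be the intersection complex of the closure of $R^\circ$, with coefficients in the sign character of the permutations of the nodes.

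**LEMMA 2.4.** — *The set $R^\circ$ is nonempty, $T_r$ is geometrically irreducible of dimension $r(2m+1)$, and the support of $\widehat P$ over $\mathbb C$ contains $T_r$.*

*Proof.* Choose $r$ general points $x_i$, and a general tangent direction at each. Take local coordinates $y_1,\dots,y_m$ at $x_i$ in which this direction is $\partial/\partial y_1$. Let $\Gamma$ be the finite scheme defined at each $x_i$ by the ideal
$$(y_1,\dots,y_m)^3+(y_2,\dots,y_m)^2,$$
which has colength $2m+1$.

By Terracini's lemma, the tangent space of $T_r$ at a general point is the annihilator of $H^0(I_\Gamma(d))$. Abo and Vannieuwenhoven [11] prove that, in every degree at least $4$, all secant varieties of the tangential variety of the Veronese variety have the expected dimension. In degree $d-1$ this says that $H^1(I_\Gamma(d-1))=0$. Hence $I_\Gamma$ is $d$-regular. It follows that $H^1(I_\Gamma(d))=0$, which gives the dimension of the irreducible variety $T_r$, and that $I_\Gamma(d)$ is globally generated.

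Let $f$ be a general section of $I_\Gamma(d)$. By Bertini's theorem, $f=0$ is smooth away from the $x_i$. At $x_i$ it has a singularity of type $A_2$, with Tjurina ideal $(y_1^2,y_2,\dots,y_m)$. This ideal contains $I_\Gamma$, so $V$ maps onto the sum of the Tjurina algebras. The $r$ singularities are therefore deformed versally and independently.

Consequently there are functions $a_1,b_1,\dots,a_r,b_r$, forming part of a system of analytic coordinates on $V$ centred at $f$, such that near $f$
$$D=\bigcup_{i=1}^r\{4a_i^3+27b_i^2=0\}.$$
The differentials of $a_i$ and $b_i$ at $f$ span the same plane as the functionals $h\mapsto h(x_i)$ and $h\mapsto(\partial h/\partial y_1)(x_i)$.

Near $f$, the set $R^\circ$ is dense in the intersection of these $r$ hypersurfaces. That intersection is a product of cuspidal curves and a manifold, and the sign character is trivial on it. So $P$ is, near $f$, a shift of its constant sheaf.

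The singular support of the constant sheaf of a cuspidal plane curve contains the whole cotangent space at the cusp. Taking the external product, we see that $(f,\xi)$ lies in the singular support of $P$ for every $\xi$ in the span of the $da_i$ and $db_i$. As the points and directions vary, these $\xi$ fill a dense subset of $T_r$.

Away from the origin, $\widehat P$ agrees with the Radon transform of $P$ up to complexes with locally constant cohomology ([8], 1.6–1.8). The Radon transform acts on projectivized singular supports by exchanging point and covector [12]. Hence every nonzero $\xi$ as above lies in the support of $\widehat P$. $\square$

*Proof of Theorem 2.3.* Spread $P$ out as in 1.3. By constructibility, the conclusions of 2.4 hold over $\mathbb F_p$ for large $p$. Fix such a $p$.

Since $D$ is a hypersurface, $K=\overline{\mathbb Q}_{\ell,D}[n-1]$ is perverse. Choose $q_0$ so that its simple constituents $P_i$ over $\mathbb F_{q_0}$ are geometrically simple. They are pure. The Mayer–Vietoris resolution of a divisor with normal crossings shows that $P$, which has weight $n-r$, is one of them. It also shows that no other $P_i$ has the same support as $P$.

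By 1.5, $\widehat K$ has weights $\le2n-j$ on the open set $\{r(\xi)\ge j\}$, and so do its subquotients ([6], 5.3.1). For $j=r+1$, this shows that $\widehat P$ is supported in $T_r$. By 2.4, its support is exactly $T_r$. For $j=r$, it shows that every $\widehat P_i$ whose support contains $T_r$ has weight at most $2n-r$.

Put $s=r(2m+1)$. Let $\Omega$ be a sufficiently small smooth dense open subset of $T_r$, consisting of points of rank $r$. On $\Omega(\mathbb F_q)$ we have
$$-q^n\widehat\Phi_q=\sum_i t_{\widehat P_i}.$$
By 1.4, a term is $O(q^{(2n-r-s-1)/2})$ unless $\widehat P_i$ has support $T_r$ and weight $2n-r$. Each remaining term is, up to sign, the trace function of a geometrically irreducible lisse sheaf on $\Omega$ of weight $2n-r-s$. Among these sheaves, the geometric isomorphism class coming from $P$ occurs once.

The orthogonality relations that follow from [7] now give
$$\Big|\sum_{\xi\in\Omega(\mathbb F_q)}q^n\widehat\Phi_q(\xi)\,\overline{t_{\widehat P}(\xi)}\Big|=(1+O_p(q^{-1/2}))\,q^{2n-r}.$$
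Since $|t_{\widehat P}|\ll q^{(2n-r-s)/2}$ on $\Omega$, we obtain
$$\sum_{\xi\in\Omega(\mathbb F_q)}|\widehat\Phi_q(\xi)|\gg_p q^{(s-r)/2}=q^{mr}.$$
The second estimate follows by the Cauchy–Schwarz inequality. $\square$

## 3. The leading term for a hypersurface

We return to the setting of 1.1 and suppose that $D$ is a geometrically irreducible hypersurface. We say that $D$ is a *cylinder* if it is invariant under translation by a nonzero vector.

**PROPOSITION 3.1.** — *There are a geometrically irreducible closed cone $\Sigma\subset T$, of dimension $s$, and closed cones*
$$\{0\}=Z_0\subset Z_1\subset\dots\subset Z_n=V^\vee,\qquad\dim Z_j\le j,$$
*all defined over $\mathbb Q$, such that*
$$|\widehat\Phi_q|\ll q^{-(s+1)/2}\,\mathbf 1_\Sigma+\sum_{j=0}^nq^{-(j+2)/2}\,\mathbf 1_{Z_j}.$$
*If $D$ is not a cylinder, $\Sigma$ spans $V^\vee$.*

*Proof.* Spread out the exact sequence of perverse sheaves
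$$0\to K'\to K=\overline{\mathbb Q}_{\ell,D}[n-1]\to I\to0,$$
where $I$ is the intersection complex of $D$.

Over $\mathbb F_p$, the sheaf $K$ has weights $\le n-1$, and its quotient of weight $n-1$ is geometrically semisimple. If $J$ is a perverse sheaf whose support has dimension less than $n-1$, then geometrically $\operatorname{Hom}(K,J)=H^{1-n}(D,J)=0$. So this quotient is $I$, and $K'$ has weights $\le n-2$.

In characteristic $p$, the sheaf $\widehat I$ is geometrically simple of weight $2n-1$. Let $\Sigma$ be the support of $\widehat I$ over $\mathbb Q$. For almost all $p$, its reduction is the support over $\mathbb F_p$. Hence $\Sigma$ is geometrically irreducible.

Choose a partition adapted to $K$, $K'$ and $I$, one of whose parts $Z_*$ is open and dense in $\Sigma$. Lemma 1.4, applied to $\widehat I$ and to $\widehat{K'}$, bounds $\widehat\Phi_q$ by $O(q^{-(s+1)/2})$ on $Z_*$ and by $O(q^{-(s_\alpha+2)/2})$ on every other part. This is the stated estimate, with $Z_j$ the closure of the union of the parts of dimension at most $j$. It also gives
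$$\sum_{\xi\notin Z_*}|\widehat\Phi_q(\xi)|^2\ll q^{-2}.\tag{1}$$

On the other hand, Parseval's formula and the Lang–Weil estimate give $\sum_\xi|\widehat\Phi_q(\xi)|^2\sim q^{-1}$. By (1) and 1.6, the rank on $Z_*$ must be $1$. Thus $\Sigma\subset T$.

Finally, suppose that $\Sigma$ does not span $V^\vee$. As it is defined over $\mathbb Q$, it is orthogonal to a nonzero vector $v_0\in\mathbb Z^n$. By Parseval's formula and (1),
$$q^{-n}\sum_v|\mathbf 1_D(v+v_0)-\mathbf 1_D(v)|^2=\sum_\xi|\widehat\Phi_q(\xi)|^2\,|\psi(\langle\xi,v_0\rangle)-1|^2\ll q^{-2}.$$
If $D+v_0\ne D$, the left side is asymptotic to $2/q$. So $D$ is a cylinder. $\square$

## 4. Level of distribution

In this section $q$ denotes a squarefree positive integer. Let $\Delta\in\mathbb Z[v_1,\dots,v_n]$ be a form whose zero set over $\overline{\mathbb Q}$ is $D$. Let $\omega(q)$ be the proportion of the vectors $v\in(\mathbb Z/q)^n$ with $\Delta(v)=0$.

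**THEOREM 4.1.** — *Suppose that $D$ is a geometrically irreducible hypersurface, that it is not a cylinder, and that $t\le n-3$. Let $g$ be a smooth function with compact support on $\mathbb R^n$. For every $\varepsilon>0$ there is $\eta>0$ such that, for $H\ge1$,*
$$\sum_{q\le H^{2-\varepsilon}}\Big|\sum_{\substack{v\in\mathbb Z^n\\ q\mid\Delta(v)}}g(v/H)-\omega(q)H^n\int g\,\Big|\ll_{g,\varepsilon}H^{n-\eta}.$$

The hypotheses hold in the situation of 2.2 whenever $X$ lies in no hyperplane, its dual variety is a hypersurface, and $n\ge2m+4$. Indeed, biduality shows that $D$ is then not a cylinder.

The exponent $2$ cannot be increased in general. The binary forms whose first two coefficients vanish have $\Delta=0$. If $g\ge0$ and $g(0)>0$, they contribute $\gg H^{n-2}$ to the inner sum for every $q$.

As in [2] and [5], we use Poisson summation and count the small vectors that reduce into each stratum. The gain comes from the treatment of $\Sigma$. We average over the modulus, as in the geometric sieve of Ekedahl and Bhargava [13], and we use the following theorem of Salberger ([14], Theorem 0.4):

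> Let $f\in\mathbb Z[y_1,\dots,y_k]$, with $k\ge3$, have degree at least $4$, and suppose that its homogeneous part of highest degree is absolutely irreducible. For $A\ge1$, the number of integer zeros of $f$ with $|y|\le A$ is $O(A^{k-2+\varepsilon})$. The constant depends only on $k$, $\deg f$ and $\varepsilon$.

Here $|\cdot|$ is the maximum norm. Let $\widehat\Phi_q$ be the normalized Fourier transform on $(\mathbb Z/q)^n$ of the indicator function of $\Delta=0$. By the Chinese remainder theorem and homogeneity, $\widehat\Phi_q=\prod_{p\mid q}\widehat\Phi_p$.

**LEMMA 4.2.** — *Under the hypotheses of 4.1, let $0<\delta\le1/4$, $Q\ge1$ and $B=Q^{1/2-\delta}$. Then*
$$\sum_{Q<q\le2Q}\ \sum_{0<|\xi|\le B}|\widehat\Phi_q(\xi)|\ll_\delta Q^{-\delta/2}.$$

*Proof.* We write $\lesssim$ for an inequality that holds up to a factor $O_\kappa(Q^\kappa)$ for every $\kappa>0$. Put $\beta=BQ^{-1/2}=Q^{-\delta}$. It suffices to show that the sum is $\lesssim\beta$.

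The cone $\Sigma$ of 3.1 is irreducible, spans $V^\vee$, and has dimension $s\le n-3$. Hence $s\ge2$ and $\deg\Sigma\ge n-s+1\ge4$.

Since $\mathrm{SL}_n(\mathbb Z)$ is Zariski dense in $\mathrm{SL}_n$, we may assume that the coordinates $\xi_1,\dots,\xi_n$ are general. This changes $B$ by a bounded factor, which is harmless. Then $Z_j$ is finite over the space of the first $j$ coordinates, and $\Sigma$ is finite over that of the first $s$. Moreover, the first $s+1$ coordinates map $\Sigma$ birationally onto a hypersurface
$$F(\xi_1,\dots,\xi_{s+1})=0,$$
where $F$ is an absolutely irreducible integral form of degree at least $4$. We enlarge $N$ so that the finiteness statements hold over $S$.

Multiply the estimates of 3.1 over the primes $p\mid q$. For the primes dividing $N$ we use only the term $j=n$, after increasing the constant. We are reduced to summing
$$u^{-(s+1)/2}\prod_{j=0}^nq_j^{-(j+2)/2}\tag{2}$$
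over the factorizations $q=uq_0\cdots q_n$ and over the nonzero vectors $|\xi|\le B$ that lie in $\Sigma$ modulo each prime dividing $u$ and in $Z_j$ modulo each prime dividing $q_j$.

Put
$$w_i=q_0\cdots q_{i-1}\quad(1\le i\le s),\qquad w_i=uq_0\cdots q_{i-1}\quad(s<i\le n).$$
Then (2) equals
$$q^{-1}u^{1/2}\prod_{i=1}^n(w_i/q)^{1/2}.$$
By the finiteness of the projections, once $\xi_1,\dots,\xi_{i-1}$ are fixed, $\xi_i$ lies in $\lesssim1$ residue classes modulo $w_i$. It therefore takes $\lesssim1+B/w_i$ values.

Restrict $u$ and the $q_j$ to dyadic intervals, which can be chosen in $\lesssim1$ ways. Let $U$ and $W_i$ be the resulting orders of magnitude of $u$ and $w_i$. There are $O(Q)$ tuples $(u,q_0,\dots,q_n)$ in these intervals, so their contribution is
$$\lesssim U^{1/2}\prod_{i=1}^n\gamma_i,\qquad\gamma_i=\Big(\frac{W_i}Q\Big)^{1/2}\Big(1+\frac B{W_i}\Big)=\Big(\frac{W_i}Q\Big)^{1/2}+\frac{\beta}{W_i^{1/2}}.\tag{3}$$
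Every $\gamma_i$ is $O(1)$. Since $q_0$ divides the nonzero vector $\xi$, we have $W_1\ll B$, and so $\gamma_1\ll\beta$. Note also that $UW_s\ll Q$ and $U\ll W_{s+1}$. It remains to absorb the factor $U^{1/2}$.

Suppose first that $W_s>B$. Then $\gamma_s\ll(W_s/Q)^{1/2}\ll U^{-1/2}$. Since $s\ge2$, the bound (3) is $O(\gamma_1)$, as required.

Suppose now that $W_s\le B$, and consider the vectors with $F(\xi)\ne0$. Choose first the $q_j$, then $\xi_1,\dots,\xi_s$, and then $\xi_{s+1}$, using for the last only the congruence modulo $w_{s+1}/u=q_0\cdots q_s$. Now $u$ divides the nonzero integer $F(\xi)$, so it takes $\lesssim1$ values instead of $O(U)$. Choose the remaining coordinates as before. The effect on (3) is to replace $\gamma_{s+1}$ by
$$\frac1U\Big(\frac{W_{s+1}}Q\Big)^{1/2}\Big(1+\frac{BU}{W_{s+1}}\Big)\ll\frac1U+\frac\beta{W_{s+1}^{1/2}}\ll U^{-1/2}.$$
The contribution is again $\lesssim\beta$.

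Finally, still with $W_s\le B$, consider the vectors with $F(\xi)=0$. Modulo $w_s$, the vector $(\xi_1,\dots,\xi_{s+1})$ lies in
$$\lesssim\prod_{j<s}q_j^{\,j}=\prod_{i\le s}\frac{w_s}{w_i}$$
residue classes. For each class $a$, apply Salberger's theorem to the polynomial $F(a+w_sy)$, whose part of highest degree is a multiple of $F$. The class contains $\lesssim(B/W_s)^{s-1}$ solutions. So $(\xi_1,\dots,\xi_{s+1})$ takes
$$\lesssim\frac{W_s}B\prod_{i\le s}\frac B{W_i}$$
values. The factors of (3) with $i>s$ are still $O(1)$, and the contribution is
$$\lesssim U^{1/2}\,\frac{W_s}B\prod_{i\le s}\frac{\beta}{W_i^{1/2}}\ll\beta^{s-1}\Big(\frac{UW_s}Q\Big)^{1/2}\ll\beta.\qquad\square$$

*Proof of Theorem 4.1.* We may assume $\varepsilon\le1$. Poisson summation gives
$$\sum_{q\mid\Delta(v)}g(v/H)=H^n\sum_{\xi\in\mathbb Z^n}\widehat\Phi_q(\xi)\,\widehat g(H\xi/q),$$
and $\xi=0$ gives the main term. Since $|\widehat\Phi_q|\le1$ and $\widehat g$ decays rapidly, the other terms are negligible for $q\le H^{1/2}$.

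Cover the remaining moduli by ranges $Q<q\le2Q$ with $H^{1/2}\le Q\le H^{2-\varepsilon}$. Take $\delta=\varepsilon/8$ and $B=Q^{1/2-\delta}$. Then $HB/Q\ge H^{\varepsilon/4}$, so the terms with $|\xi|>B$ are negligible as well. By 4.2, each range contributes $O(H^{n-\delta/4})$, and there are $O(\log H)$ ranges. $\square$

## 5. Complements

**5.1.** We recall Richert's weighted sieve ([15], Theorem 25.1), which is also the one used in [2]. Consider a nonnegative sequence supported on $[1,M]$, of total mass $A$. Suppose that its density function satisfies $\omega(p)<1$ and $\omega(p)=1/p+O(p^{-3/2})$. Suppose also that the remainders to the squarefree moduli $q\le M^\alpha$ have absolute sum $O(AM^{-\eta})$ for some $\eta>0$. If $\nu$ is an integer with
$$\nu>\frac1\alpha+\frac{\log4}{\log3}-1,$$
then the sequence has mass $\gg A/\log M$ on the integers having at most $\nu$ distinct prime factors, all larger than a fixed positive power of $M$.

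**COROLLARY 5.2.** — *Under the hypotheses of 4.1, let $e=\deg\Delta$, and suppose that no prime divides all the values of $\Delta$. Let $\mathcal B\subset\mathbb R^n$ be a closed ball on which $\Delta\ne0$. There is $\kappa>0$ such that, for large $H$, there are $\gg H^n/\log H$ vectors $v\in H\mathcal B\cap\mathbb Z^n$ for which $\Delta(v)$ has at most $\lfloor e/2\rfloor+1$ distinct prime factors, all larger than $H^\kappa$.*

*Proof.* Apply 5.1 to the values $|\Delta(v)|$ weighted by $g(v/H)$, where $g\ge0$ is nonzero and supported in $\mathcal B$. The estimate for $\omega(p)$ is that of Lang and Weil. By 4.1, any $\alpha<2/e$ is allowed, and $\log4/\log3-1<1/2$. $\square$

**COROLLARY 5.3.** — *For large $M$, there are $\gg M/\log M$ quartic fields with Galois group $\mathfrak S_4$ whose discriminant is squarefree, is at most $M$ in absolute value, and has at most $7$ prime factors. The same holds for quintic fields with Galois group $\mathfrak S_5$, with $21$ prime factors.*

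*Proof.* For $k=4$, let $V$ be the space of pairs of ternary quadratic forms. For $k=5$, let it be the space of quadruples of alternating $5\times5$ matrices. We use the following results of Bhargava [16], [17].

- Each $v\in V(\mathbb Z)$ defines a ring $\mathcal O_v$ of rank $k$ whose multiplication table is polynomial in $v$. Its discriminant $\Delta(v)$ has degree $n$, equal to $12$ or $40$, and generates the invariants of $\mathrm{SL}_2\times\mathrm{SL}_3$ or $\mathrm{SL}_4\times\mathrm{SL}_5$.
- Each maximal order arises from exactly one orbit of $(\mathrm{GL}_2\times\mathrm{SL}_3)(\mathbb Z)$ or $(\mathrm{GL}_4\times\mathrm{SL}_5)(\mathbb Z)$.
- There are $O(M/p^2)$ orbits with $|\Delta|\le M$ for which $\mathcal O_v$ is an order in an $\mathfrak S_k$-field and is not maximal at $p$ ([16], Proposition 23; [17], Proposition 19).

The space $V$ is the space of linear forms on $X=\mathbb P^1\times\mathbb P^2$ embedded by $\mathcal O(1,2)$, or on $X=\mathbb P^3\times\mathrm{Gr}(2,5)$ embedded by $\mathcal O(1,1)$. By the product theorem for dual varieties ([18], Chapter 1, §5), the dual of $X$ is a hypersurface. Being invariant, it is $\Delta=0$. We have $m=3$ or $9$, so $n\ge2m+4$. No prime divides every value of $\Delta$, since the ring $\mathbb Z^k$ has discriminant $1$.

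Corollary 5.2 therefore applies. Take $H\asymp M^{1/n}$ such that $|\Delta|\le M$ on $H\mathcal B$. We obtain $\gg M/\log M$ vectors for which $\Delta(v)$ has at most $7$, respectively $21$, distinct prime factors, all larger than $H^\kappa$. The arithmetic group acts properly on the real locus $\Delta\ne0$, so each orbit meets $H\mathcal B$ in $O(1)$ points.

We discard three sets of vectors, each of size $o(M/\log M)$.

- The vectors for which $\mathcal O_v\otimes\mathbb Q$ is not an $\mathfrak S_k$-field. There are $O(H^{n-1/2}\log H)$ of them, by Cohen's form of Hilbert's irreducibility theorem [19].
- Among the others, those for which $\mathcal O_v$ is not maximal at some $p>H^\kappa$. There are $O(MH^{-\kappa})$ of them.
- The vectors for which the trace form of $\mathcal O_v$ has corank at least $2$ modulo some $p>H^\kappa$. This condition defines a proper closed subset of the irreducible hypersurface $D$. By [13], Theorem 3.3, there are $O(H^{n-\kappa}+H^{n-1})$ such vectors.

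For each remaining $v$, the ring $\mathcal O_v$ is the ring of integers of an $\mathfrak S_k$-field. The ramified primes exceed $5$, so they are tame. The exponent of such a prime $p$ in $\Delta(v)$ is then the corank of the trace form modulo $p$, which is $1$. Hence $\Delta(v)$ is squarefree. Each field arises from $O(1)$ of these vectors, and the corollary follows. $\square$
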